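\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lct}{lct}
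\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Computability of tangent cones and local volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the exact local volume and the two-step degeneration of any klt singularity from its equations. It finds the metric tangent cones of K\"ahler--Einstein limit spaces, and it decides the existence of Sasaki--Einstein metrics, including irregular ones.
\end{abstract}
\maketitle

\section{Introduction}

The tangent cones of singular K\"ahler--Einstein metrics are governed by algebraic geometry. Let $X$ be a non-collapsed Gromov--Hausdorff limit of polarized K\"ahler--Einstein manifolds of dimension $n$. Donaldson and Sun \cite{DS1,DS2} showed that $X$ is a projective variety with klt singularities and that it has a unique tangent cone $C$ at each point $x$. This cone is an affine variety, reached from the germ of $X$ by two degenerations
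\[
X\rightsquigarrow W\rightsquigarrow C .
\]

Both steps make sense for an arbitrary klt singularity $x\in X=\Spec R$. For a valuation $v$ centered at $x$, let $A(v)$ be its log discrepancy and put $\fa_\lambda(v)=\{f\in R: v(f)\ge\lambda\}$. Following C.~Li \cite{Li1}, set
\[
\vol(v)=\lim_{\lambda\to\infty}\frac{\dim R/\fa_\lambda(v)}{\lambda^n/n!},\qquad
\hvol(v)=A(v)^n\vol(v),
\]
with $\hvol(v)=\infty$ if $A(v)=\infty$. The limit exists by \cite{Cut}. The infimum of $\hvol$ is the \emph{local volume} $\hvol(x,X)$. It is attained by a valuation $v$ that is unique up to scaling \cite{Blu,XZ1}. The cone $W$ is $\Spec\gr_vR$ \cite{LX,XZ2}, and $C$ is the unique K-polystable degeneration of $W$ \cite{LWX}. On a limit space the volume density at $x$ is $\hvol(x,X)/n^n$.

So the equations of $X$ determine $C$, but these theorems do not say how to find it. The minimization runs over an infinite-dimensional space, and the minimizer can have irrational weights. Even to confirm a correct guess one must prove K-semistability, which consists of infinitely many inequalities. Finite criteria exist for cones with many symmetries, such as toric cones \cite{MSY,FOW} and cones of complexity one \cite{IS,CS}. Other examples have been treated individually; see the survey \cite{Zhu}. We know of no published procedure for general singularities, even in dimension three. Our first result provides one.

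\begin{theorem}[Computability of the two-step degeneration]\label{t:main}
There is an algorithm that takes the equations over $\overline\Q$ of an affine klt variety $X=\Spec R$ and a point $x\in X$, and returns
\begin{enumerate}
\item the real algebraic number $\hvol(x,X)$, given by its minimal polynomial and an isolating interval;
\item the minimizer $v$, given by generators of $R$ and real algebraic weights;
\item equations for $W$ and $C$, together with their Reeb vector.
\end{enumerate}
\end{theorem}

In particular, the metric tangent cone of a limit space, as an affine variety with a Reeb vector, can be computed from the local equations. A Ricci-flat K\"ahler cone metric is the same as a Sasaki--Einstein metric on the link, and we also obtain the following.

\begin{corollary}[Decidability of the Sasaki--Einstein problem]\label{c:SE}
Let $Y$ be a Fano cone over $\overline\Q$ with an isolated singularity. One can decide whether some vector in its Reeb cone is the Reeb vector of a Ricci-flat K\"ahler cone metric, and if so compute that vector.
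\end{corollary}

The algorithm is uniform in parameters.

\begin{theorem}[Computability in families]\label{t:family}
Let $(X_b,x_b)_{b\in B}$ be an algebraic family of pointed affine klt varieties, defined over $\overline\Q$. One can compute a finite partition of $B$ into locally closed sets on which $\hvol(x_b,X_b)$ is constant, together with the values taken.
\end{theorem}

\begin{remark}
The existence of such a partition is a theorem of Xu \cite{Xu1}. His proof uses the boundedness of complements and does not produce the partition.
\end{remark}

\begin{corollary}[Densities of Fano limits]\label{c:limits}
Given $n$, one can compute the finite set of all volume densities of Gromov--Hausdorff limits of K\"ahler--Einstein Fano $n$-folds. One can also compute an integer $r$ such that $-rK$ is very ample on every such limit.
\end{corollary}

The difficulty in Theorem \ref{t:main} is to know when to stop. K-semistability of a cone asserts that two real numbers are equal, so approximating the local volume cannot by itself confirm it. We show that a K-polystable cone has a finite certificate. The discreteness of local volumes \cite{XZ3} implies that such a cone satisfies a strengthened form of the stability inequality (Proposition \ref{p:uniform}). The extra margin absorbs the error made by testing only ideals of bounded colength (Theorem \ref{t:test}). The size of the gap between volumes is never needed by the algorithm: it enters only in the proof that the search for a certificate ends.

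\section{Preliminaries}

We work over $\C$ and assume $n\ge2$.

\subsection{Fano cones}\label{ss:cones}

Let $\T$ be an algebraic torus with character lattice $M$, and put $N_\R=\mathrm{Hom}(M,\R)$. A \emph{Fano cone} is an affine klt variety $C=\Spec R$ with an effective $\T$-action, $R=\bigoplus_{\chi\in M}R_\chi$, such that $R_0=\C$ and the \emph{Reeb cone}
\[
N^+=\{\xi\in N_\R:\langle\chi,\xi\rangle>0\text{ whenever }\chi\ne0\text{ and }R_\chi\neq0\}
\]
is non-empty. We write $o$ for the vertex and $\fm$ for its ideal. Elements of the spaces $R_\chi$ are called homogeneous. We call $\T$ \emph{maximal} if it lies in no larger torus acting effectively on $C$.

Let $\cV$ be the set of $\T$-invariant quasi-monomial valuations that are non-negative on $R$, including the trivial one. Such a valuation is determined by its values on homogeneous elements. Its \emph{twist} by $\zeta\in N_\R$ is the invariant quasi-monomial valuation defined by
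\[
v_\zeta(f)=v(f)+\langle\chi,\zeta\rangle\qquad(0\ne f\in R_\chi).
\]
The twists of the trivial valuation are denoted $\wt_\zeta$, and we write $\wt_\xi+sv$ for $(sv)_\xi$. There is a rational weight $\chi_0\in M_\Q$, the weight of a homogeneous generator of $K_C^{\otimes r}$ divided by $r$, such that
\begin{equation}\label{e:twist}
A(v_\zeta)=A(v)+\langle\chi_0,\zeta\rangle\qquad\text{whenever }v,v_\zeta\in\cV;
\end{equation}
see \cite{LX}. Since $C$ is klt, $\chi_0$ is positive on $\overline{N^+}\setminus\{0\}$. So $\chi_0$ lies in the interior of the cone spanned by the weights of $R$.

The function $\vol(\xi)=\vol(\wt_\xi)$ on $N^+$ is a rational function with rational coefficients, read off from the multigraded Hilbert series \cite{MSY,CS}.

\begin{definition}
A vector $\xi\in N^+$ is \emph{balanced} if $\langle\chi_0,\xi\rangle=1$ and $d\log\vol|_\xi=-n\chi_0$.
\end{definition}

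The second condition says that $\xi$ is a critical point of $\hvol$ on $N^+$. It holds if $\wt_\xi$ is a minimizer with $A(\wt_\xi)=1$.

\subsection{Stable degenerations}

Let $x\in X=\Spec R$ be a point of an affine klt variety. Choose non-zero generators $f_1,\dots,f_l$ of $R$ vanishing at $x$, so that $R=\C[z_1,\dots,z_l]/I$. Positive weights $a=(a_1,\dots,a_l)$ define a filtration of $R$, whose $\lambda$-th ideal is generated by the monomials of weight at least $\lambda$. Its graded ring is $\C[z]/\ini_aI$, where $\ini_a$ takes the terms of lowest weight. If $\ini_aI$ is prime, the filtration is that of a valuation centered at $x$.

For integer weights, the Rees algebra gives a flat family over $\C$ with general fiber $X$ and central fiber $X_0=\Spec\C[z]/\ini_aI$. We call it a \emph{special degeneration} if $X_0$ is klt and the total space is $\Q$-Gorenstein. The definition for pairs is analogous.

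A special degeneration of a Fano cone $C$ is \emph{equivariant} if the $f_i$ are homogeneous. Then $C$ and $C_0$ have the same $\T$-Hilbert series and the same weight $\chi_0$. If $v$ is the valuation of the degeneration and $\eta$ is the induced grading of $C_0$, then
\begin{equation}\label{e:A}
A_C(v)=A_{C_0}(\wt_\eta);
\end{equation}
see \cite{LX,LWX}. We use the following three known results.

\begin{theorem}[\cite{Blu,Xu1,XZ1,LX,XZ2}]\label{t:SD}
Let $x\in(X=\Spec R,D)$ be klt, with $D$ an effective $\Q$-divisor.
\begin{enumerate}
\item The function $\hvol$ has a minimizer $v$. It is quasi-monomial and unique up to scaling, hence invariant under every torus acting on $x\in(X,D)$.
\item The ring $\gr_vR$ is finitely generated. Put $W=\Spec\gr_vR$ and let $D_W$ be the induced divisor. Then $(W,D_W)$ is klt, the grading gives its minimizer, and $\hvol(o,W,D_W)=\hvol(x,X,D)$.
\item Suppose that $f_1,\dots,f_l$ as above have initial forms generating $\gr_vR$. Then $v$ is defined by the weights $v(f_i)$, and suitable positive integer weights give the same initial ideal and a special degeneration to $(W,D_W)$.
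\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{LX,LWX}]\label{t:K}
Let $C$ be a Fano cone and $\xi\in N^+$.
\begin{enumerate}
\item $(C,\xi)$ is K-semistable if and only if $\wt_\xi$ minimizes $\hvol$.
\item A K-semistable $(C,\xi)$ is K-polystable if and only if every equivariant special degeneration with $(C_0,\xi)$ K-semistable has $C_0\cong C$ equivariantly. This property does not depend on the choice of a torus whose Reeb cone contains $\xi$.
\item A K-semistable $(C,\xi)$ has an equivariant special degeneration to a K-polystable cone, and the latter is unique up to isomorphism.
\end{enumerate}
\end{theorem}

The reader may take (1) and (2) as the definitions of the two stability notions.

\begin{theorem}\label{t:vol}\leavevmode
\begin{enumerate}
\item \textup{(\cite{BL})} For a special degeneration, $\hvol(o,X_0)\le\hvol(x,X)$.
\item \textup{(\cite{XZ3})} The local volumes of $n$-dimensional klt singularities without boundary have no accumulation point other than $0$.
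\end{enumerate}
\end{theorem}

\subsection{Algorithms}\label{ss:alg}

Our \emph{programs} handle discrete data and complex numbers. They access complex numbers only through field operations, equality tests and the choice of a root of a polynomial, and they must be correct for every choice of roots. On inputs over $\overline\Q$ they are algorithms in the usual sense. Real algebraic weights and volumes count as discrete data. First-order statements about them are decidable by Tarski's theorem.

The following standard tasks can be carried out by programs \cite{GP,BM}: computing initial ideals, Hilbert series, multiplicities, normalizations and log resolutions, and testing primality, normality and whether $rK$ is Cartier for a given $r$. So a program can verify that a degeneration is special, once it is given the Cartier indices.

A terminating run of a program involves finitely many complex numbers. Let $k\subset\C$ be an algebraically closed subfield, and let $P$ be the $k$-algebra generated by these numbers and the inverses of the non-zero ones. Any $k$-homomorphism $P\to\C$ preserves every operation and the result of every test. It therefore turns the run into a valid run, on the specialized input, with the same discrete output. We call this \emph{specializing the run}.

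\begin{lemma}\label{l:family}
Suppose that a program computes a discrete invariant of each member of an algebraic family of inputs with base $B$. Then a program can compute a finite partition of $B$ into locally closed sets on which the invariant is constant, together with its values.
\end{lemma}

\begin{proof}
We may assume that $B$ is affine and irreducible. Let $k$ be the algebraic closure of the field generated by the coefficients of the family. Arithmetic in $\overline{k(B)}$ reduces to arithmetic in $k$, so we can run the program on the generic member. The run ends, because $\overline{k(B)}$ embeds in $\C$ over $k$. Form $P$ as above, including the coordinates of $B$ among its generators. The morphism $\Spec P\to B$ is dominant, and elimination gives a dense open subset of its image. By specializing the run we see that the invariant is constant there. Repeat on the complement, which has smaller dimension.
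\end{proof}

\section{Uniform stability of polystable cones}

In this section and the next, $C=\Spec R$ is a Fano cone, $\xi$ is balanced, and $V=\vol(\xi)$. For $0\ne f\in R_\chi$ we write $\chi(f)=\chi$ and $d(f)=\langle\chi,\xi\rangle$.

We first recall the expected vanishing order $S$ (compare \cite{XZ1}) in a form that gives explicit constants. For $v\in\cV$, choose a homogeneous basis $\mathcal B$ of $R$ such that each $\fa_\lambda(v)$ is spanned by a subset of $\mathcal B$. For $t>0$ and a function $\phi$ on $\mathcal B$, put
\[
Z(t)=\sum_{g\in\mathcal B}e^{-td(g)},\qquad
\E_t[\phi]=\frac1{Z(t)}\sum_{g\in\mathcal B}\phi(g)e^{-td(g)} .
\]
The number of $g\in\mathcal B$ with $d(g)<\lambda$ is asymptotic to $V\lambda^n/n!$. Hence, as $t\to0$,
\begin{equation}\label{e:moments}
t^nZ(t)\to V,\qquad t\,\E_t[d]\to n,\qquad t^2\,\E_t[d^2]\to n(n+1).
\end{equation}
The same count for $\wt_\xi+sv$ gives
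\begin{equation}\label{e:laplace}
\E_t[e^{-stv}]\to\vol(\wt_\xi+sv)/V\qquad(s\ge0).
\end{equation}
Viewed as functions of $\xi\in N^+$, the $\log(t^nZ(t))$ are convex and converge to the smooth function $\log\vol$. So their gradients converge, and since $\xi$ is balanced,
\begin{equation}\label{e:bary}
t\,\E_t[\chi]\to n\chi_0 .
\end{equation}

By the Izumi inequality of \cite{Li1}, applied to $\wt_\xi+v$, the function $v$ on $\mathcal B$ is at most a constant times $d$. So $t^2\E_t[v^2]$ stays bounded. We have
\begin{equation}\label{e:taylor}
1-st\,\E_t[v]\le\E_t[e^{-stv}]\le1-st\,\E_t[v]+\tfrac12s^2t^2\,\E_t[v^2].
\end{equation}
Letting $t\to0$ and then $s\to0$, we see from \eqref{e:laplace} that the limit
\[
S(v)=\frac1n\lim_{t\to0}t\,\E_t[v]
\]
exists. It does not depend on $\mathcal B$. We also put
\[
\Theta(v)=\sup\{v(f)/p:\ p\ge1,\ p\chi_0\in M,\ 0\ne f\in R_{p\chi_0}\}.
\]

\begin{lemma}\label{l:S}
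Let $v\in\cV$.
\begin{enumerate}
\item If $v_\zeta\in\cV$, then $S(v_\zeta)=S(v)+\langle\chi_0,\zeta\rangle$. So $A-S$ is unchanged by twisting.
\item $v(f)\le nS(v)\,d(f)$ for every homogeneous $f\neq0$.
\item $\vol(\wt_\xi+sv)\le V\big(1-nsS(v)+n^4s^2S(v)^2\big)$ for $s\ge0$.
\item If $v$ is centered at $o$, then $S(v)^n\vol(v)\ge V$.
\item $nS(v)\le(n-1)\Theta(v)+v(h)/p$ for every $p\ge1$ and $0\ne h\in R_{p\chi_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from \eqref{e:bary} and \eqref{e:twist}.

(2) We may assume that $f$ is not constant. Two filtrations of a finite-dimensional space have a common adapted basis, so we may choose $\mathcal B$ adapted also to the ideals $f^iR$. Let $j(g)$ be the largest $i$ with $g\in f^iR$. The sum of $e^{-td(g)}$ over the $g$ with $j(g)\ge i$ is $e^{-itd(f)}Z(t)$. Summing over $i\ge1$ gives
\begin{equation}\label{e:j}
t\,\E_t[j]\to1/d(f).
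\end{equation}
Now average the inequality $v(g)\ge j(g)v(f)$.

(3) By (2) and \eqref{e:moments}, $\limsup t^2\E_t[v^2]\le n^3(n+1)S(v)^2\le 2n^4S(v)^2$. Apply \eqref{e:taylor}.

(4) By (2), $S=S(v)$ is positive. Jensen's inequality gives
\[
\E_t\big[e^{td-tv/S}\big]\ge\exp\big(t\,\E_t[d]-t\,\E_t[v]/S\big).
\]
The left side tends to $S^n\vol(v)/V$ and the right side tends to $1$.

(5) Let $\Gamma\subset M_\R\times\R$ be the convex cone generated by $(0,-1)$ and the points $(\chi(g),v(g))$ with $g\neq0$ homogeneous. By (2), it is the region under the graph of a finite, concave, homogeneous function $\theta$ on the weight cone, up to boundary points.

We claim that $\theta(\chi_0)=\Theta(v)$. Clearly $\theta(\chi_0)\ge\Theta(v)$. Conversely, suppose that $\chi_0=\sum\alpha_i\chi(g_i)$ with $\alpha_i\ge0$. These conditions on $\alpha$ define a rational polyhedron, in which rational points are dense. For rational $\alpha$ and divisible $p$, the product $\prod g_i^{p\alpha_i}$ lies in $R_{p\chi_0}$. So $\sum\alpha_iv(g_i)\le\Theta(v)$, which proves the claim.

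Since $\chi_0$ is interior to the weight cone, $\theta$ has a supporting linear function there. That is, there is $\zeta\in N_\R$ with $\langle\chi_0,\zeta\rangle=\Theta(v)$ and $v(g)\le\langle\chi(g),\zeta\rangle$ for all homogeneous $g\neq0$. Choose $\mathcal B$ as in (2) with $f=h$. Writing $g=h^{j(g)}g'$ and applying the last bound to $g'$, we get
\[
v(g)\le j(g)v(h)+\langle\chi(g),\zeta\rangle-j(g)\,p\,\Theta(v).
\]
Average this using \eqref{e:bary}, \eqref{e:j} and $d(h)=p$.
\end{proof}

It follows that
\begin{equation}\label{e:ss}
(C,\xi)\text{ is K-semistable}\iff A\ge S\text{ on }\cV .
\end{equation}
Indeed, if $\wt_\xi$ is a minimizer, then $(1+sA(v))^n\vol(\wt_\xi+sv)\ge V$, and (3) gives $A(v)\ge S(v)$ as $s\to0$. Conversely, the minimizer lies in $\cV$, so $A\ge S$ and (4) give $\hvol(o,C)\ge V$.

\begin{proposition}\label{p:uniform}
Suppose that $(C,\xi)$ is K-polystable and $\T$ is maximal. There is $c_0>0$, depending only on $n$ and $V$, such that
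\[
A(v)+c\,v(h)/p\ \ge\ (1+c)\,S(v)
\]
for all $c\in[0,c_0]$, $v\in\cV$, $p\ge1$ and $0\ne h\in R_{p\chi_0}$.
\end{proposition}

\begin{proof}
By Theorem \ref{t:vol}(2) there is a rational $\tau\in(0,1/n)$ such that no $n$-dimensional local volume lies in $[(1-n\tau)^nV,V)$. Take any $m\ge1$ and $0\neq f\in R_{m\chi_0}$, and put $D=\frac\tau m\Div f$. We claim that $\wt_\xi$ is a minimizer for the pair $(C,D)$.

By Lemma \ref{l:S}(2) and \eqref{e:ss}, $v(D)\le n\tau A(v)$ for $v\in\cV$. An equivariant log resolution then shows that $(C,D)$ is klt. Its minimizer $w$ lies in $\cV$, so
\[
\hvol(o,C,D)\ge(1-n\tau)^nV .
\]
Apply Theorem \ref{t:SD}(3) with homogeneous generators. This gives an equivariant special degeneration of $(C,D)$ to $(W,D_W)$, where $W=\Spec\gr_wR$. The extension of $D$ to the total space is a multiple of a principal divisor, so this is also a special degeneration of $C$ to $W$. Therefore
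\[
V=\hvol_W(\wt_\xi)\ge\hvol(o,W)\ge\hvol(o,W,D_W)=\hvol(o,C,D)\ge(1-n\tau)^nV .
\]
The choice of $\tau$ forces $\hvol(o,W)=V$. So $(W,\xi)$ is K-semistable, and $W\cong C$ equivariantly by Theorem \ref{t:K}(2).

The ring $\gr_wR$ is graded by the lattice $\Lambda\subset M\times\R$ generated by the pairs $(\chi(g),w(g))$. The corresponding torus acts effectively on $W$ and contains $\T$. By maximality the projection $\Lambda\to M$ is an isomorphism, which means that $w=\wt_\zeta$ for some $\zeta\in N^+$. On valuations of this form, the normalized volume of $(C,D)$ is $(1-\tau)^n$ times that of $C$. The latter is smallest at $\xi$, and the claim follows.

For $v\in\cV$ and $s>0$, the claim gives
\[
\big(1-\tau+s(A(v)-\tau v(f)/m)\big)^n\vol(\wt_\xi+sv)\ge(1-\tau)^nV .
\]
Use Lemma \ref{l:S}(3), let $s\to0$, and take the supremum over $m$ and $f$. We obtain
\[
A(v)\ge(1-\tau)S(v)+\tau\Theta(v).
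\]
By Lemma \ref{l:S}(5), this implies the stated inequality for $c=c_0=\tau/(n-1)$. The inequality holds for $c=0$ by \eqref{e:ss}, and hence for all intermediate $c$.
\end{proof}

\begin{remark}
That polystability implies a uniform stability condition is known for Fano varieties \cite{LXZ} and for cones \cite{Hua,Li2}; see also the valuative criterion in \cite{Wan}. We have proved the form that we need directly. A gap between volumes was used in \cite{Sun} to force equality of volume densities, in the setting of bubble limits. Lemma \ref{l:S}(5) is a version for cones of an inequality of Fujita \cite{Fuj}, and bases adapted to two filtrations are used as in \cite{AZ}.
\end{remark}

\section{A finite test for K-polystability}

Fix non-constant homogeneous generators $z_1,\dots,z_l$ of $R$, and put $\delta=\min_id(z_i)$. The set
\[
\Pi=\Big\{\alpha\in\R^l_{\ge0}:\ \sum\alpha_i\chi(z_i)=\chi_0\Big\}
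\]
is a non-empty rational polytope. Let $p$ be a common denominator of its vertices, and let $\cH\subset R_{p\chi_0}$ be the finite set of monomials $z^{p\alpha}$ with $\alpha$ a vertex.

\begin{lemma}\label{l:twist}
Every $v\in\cV$ has a twist $v'\in\cV$ with $v'(h)=0$ for some $h\in\cH$.
\end{lemma}

\begin{proof}
By linear programming duality,
\[
\min_{\alpha\in\Pi}\sum\alpha_iv(z_i)=\max\{\langle\chi_0,\zeta\rangle:\ \langle\chi(z_i),\zeta\rangle\le v(z_i)\text{ for all }i\}.
\]
Take an optimal vertex $\alpha$ and an optimal $\zeta$. Then $v'=v_{-\zeta}$ is non-negative on the $z_i$, hence on $R$, and $v'(z^{p\alpha})=0$.
\end{proof}

Fix also a non-zero $g\in\fm$ in the Jacobian ideal of $C$, and let $\mu$ be the multiplicity of $R/(g)$ at $o$. The next lemma is the uniform approximation argument of Ein--Lazarsfeld--Smith \cite{ELS} and Blum \cite{Blu}, with explicit constants.

\begin{lemma}\label{l:ELS}
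Let $w\in\cV$ be centered at $o$, let $\lambda>0$, and suppose that $\fa=\fa_\lambda(w)$ contains $\fm^q$. Then
\[
\mult(\fa)\le(\lambda+A(w))^n\vol(w)+n\mu q^{n-1}.
\]
\end{lemma}

\begin{proof}
For $j\ge1$ put $\fb=\fa_{j(\lambda+A(w))}(w)$. Since $C$ is klt, $\fb$ lies in its multiplier ideal $\cJ(\fb)$. Takagi's subadditivity theorem \cite{Tak} gives $g\,\cJ(\fb^{s+t})\subset\cJ(\fb^s)\cJ(\fb^t)$ for $s,t>0$. Moreover,
\[
w(\cJ(\fb^{1/j}))\ge w(\fb)/j-A(w)\ge\lambda .
\]
Hence $g^j\fb\subset\cJ(\fb^{1/j})^j\subset\fa^j$. It follows that
\begin{align*}
\dim R/\fa^j&=\dim R/(\fa^j:g^j)+\dim R/(\fa^j+(g^j))\\
&\le\dim R/\fb+j\dim R/(\fm^{qj}+(g)).
\end{align*}
Multiply by $n!/j^n$ and let $j\to\infty$.
\end{proof}

For $h\in\cH$, a rational $c>0$ and an $\fm$-primary ideal $\fa$, put
\[
\lct_{h,c}(\fa)=\inf_w\frac{A(w)+c\,w(h)/p}{w(\fa)},
\]
where $w$ runs over the quasi-monomial valuations centered at $o$. As for the usual log canonical threshold, the infimum is attained by a divisor on any log resolution of $h\fa$. In particular it is a computable rational number.

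\begin{definition}\label{d:cert}
A \emph{certificate} for $(C,\T,\xi)$ consists of the choices above, rational numbers $c,s\in(0,1]$ and an integer $q\ge1$, such that
\begin{equation}\label{e:num}
\Big(1+\frac s{1+c}\Big)^n\Big[\Big(1+\frac2{q\delta}\Big)^n(1-ns+n^4s^2)+\frac{n\mu}{q\delta^nV}\Big]<1
\end{equation}
and
\begin{equation}\label{e:test}
\lct_{h,c}(\fa)^n\mult(\fa)\ge(1+c)^nV
\end{equation}
for all $h\in\cH$ and all $\T$-invariant ideals $\fa$ with $\fm^q\subset\fa\subset\fm$.
\end{definition}

For $c=0$, the left side of \eqref{e:test} is the normalized multiplicity of \cite{Liu}. The following theorem is the core of the paper.

\begin{theorem}\label{t:test}\leavevmode
\begin{enumerate}
\item If $\xi$ is algebraic, a program can check whether given data form a certificate.
\item If $(C,\xi)$ is K-polystable and $\T$ is maximal, then a certificate exists.
\item If a certificate exists, then $(C,\xi)$ is K-polystable.
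\end{enumerate}
\end{theorem}

\begin{proof}
(1) The numbers $V$ and $\delta$ are real algebraic and computable, so \eqref{e:num} can be checked. The ideals in \eqref{e:test} correspond to the $\T$-invariant submodules of $\fm/\fm^q$, which form a closed subset of a finite union of Grassmannians. By Lemma \ref{l:family}, the left side of \eqref{e:test} takes finitely many values on this set, and these can be computed.

(2) Take a rational $c\in(0,\min(c_0,1)]$. The function
\[
s\mapsto\Big(1+\frac s{1+c}\Big)^n(1-ns+n^4s^2)
\]
has value $1$ and derivative $-nc/(1+c)$ at $s=0$. So \eqref{e:num} holds if we take $s$ small and then $q$ large.

Let $h\in\cH$ and let $\fa$ be invariant and $\fm$-primary. On an equivariant log resolution we find $w\in\cV$ computing $\lct_{h,c}(\fa)$. Since $\fa^j\subset\fa_{jw(\fa)}(w)$, we have $\mult(\fa)\ge w(\fa)^n\vol(w)$. Proposition \ref{p:uniform} and Lemma \ref{l:S}(4) now give
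\[
\lct_{h,c}(\fa)^n\mult(\fa)\ge(1+c)^nS(w)^n\vol(w)\ge(1+c)^nV .
\]

(3) We show that
\begin{equation}\label{e:strict}
A(v)>S(v)\quad\text{for every }v\in\cV\text{ not of the form }\wt_\zeta .
\end{equation}
Suppose that $v$ violates this. By Lemmas \ref{l:twist} and \ref{l:S}(1), we may assume that $v(h)=0$ for some $h\in\cH$. Since $v$ is non-trivial, $S(v)>0$ by Lemma \ref{l:S}(2). Rescale so that $A(v)\le S(v)=1$, and put $w=\wt_\xi+sv$. Then
\[
A(w)\le1+s\le2,\qquad w(h)=p,\qquad w(\fm)\ge\delta,\qquad\vol(w)\le V(1-ns+n^4s^2).
\]
The ideal $\fa=\fa_{q\delta}(w)$ is invariant and lies between $\fm^q$ and $\fm$. Testing with $w$ gives
\[
\lct_{h,c}(\fa)\le\frac{1+c+s}{q\delta},
\]
and Lemma \ref{l:ELS} gives
\[
\mult(\fa)\le(q\delta+2)^nV(1-ns+n^4s^2)+n\mu q^{n-1}.
\]
By \eqref{e:num}, these two bounds contradict \eqref{e:test}. This proves \eqref{e:strict}.

Since $A=S$ on the valuations $\wt_\zeta$, the cone is K-semistable by \eqref{e:ss}. Consider an equivariant special degeneration, with valuation $v$, such that $(C_0,\xi)$ is K-semistable. Then $\xi$ is balanced on $C_0$ for the torus generated by $\T$ and the induced grading $\eta$. Using \eqref{e:A} and Lemma \ref{l:S}(1) on $C_0$, we get
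\[
A_C(v)=A_{C_0}(\wt_\eta)=S_{C_0}(\wt_\eta)=S_C(v).
\]
The last equality holds because an adapted basis of $R$ gives a basis of $\gr_vR$ with the same weights. By \eqref{e:strict}, $v=\wt_\zeta$ for some $\zeta$. So $C_0\cong C$ equivariantly.
\end{proof}

\section{Computation of the two-step degeneration}

Let $x\in X=\Spec R$ be a point of an affine klt variety.

\begin{definition}
A \emph{witness} for $x\in X$ consists of the following finite data, including the Cartier indices needed to check them.
\begin{enumerate}
\item Non-zero generators $f_1,\dots,f_l$ of $R=\C[z]/I$ vanishing at $x$, and positive real algebraic weights $a$, such that $\ini_aI$ is prime and
\begin{equation}\label{e:LP}
\min\{A(u):\ u(f_i)\ge a_i\text{ for all }i\}=1.
\end{equation}
We write $v$ for the valuation defined by $a$. We equip $W=\Spec\gr_vR$ with the torus generated by its grading.
\item Positive integer weights on the $f_i$ that give the same initial ideal and a special degeneration of $X$ to $W$.
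\item An equivariant special degeneration of $W$ to a cone $C$.
\item A Fano cone structure on $C$, with torus $\T$, such that the grading inherited from $v$ is given by a balanced algebraic vector $\xi$.
\item A certificate for $(C,\T,\xi)$.
\end{enumerate}
\end{definition}

A program can check whether given data form a witness. For \eqref{e:LP}, take a log resolution of $X$ and $\Div(f_1\cdots f_l)$. Retracting a valuation to a monomial one on this resolution preserves the values $u(f_i)$ and does not increase $A(u)$. So the minimum is attained, and it is found by solving finitely many linear programs. The other conditions are covered by Section \ref{ss:alg} and Theorem \ref{t:test}(1).

\begin{lemma}\label{l:sound}
Given a witness, $v$ is the minimizer, $\hvol(x,X)=\vol(\xi)$, and $C$ is the K-polystable degeneration of $W$.
\end{lemma}

\begin{proof}
Put $V=\vol(\xi)$. The gradings of $W$ and $C$ have the same Hilbert function, so $\vol(v)=V$. By Theorem \ref{t:test}(3), $(C,\xi)$ is K-polystable. Theorem \ref{t:vol}(1) then gives
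\[
\hvol(x,X)\ge\hvol(o,W)\ge\hvol(o,C)=V .
\]
Let $u$ attain the minimum in \eqref{e:LP}. It is centered at $x$, and $u\ge v$ on $R$ by the definition of $v$. So $\hvol(u)=\vol(u)\le V$. Hence $u$ is a minimizer and $\hvol(x,X)=\vol(u)=V$.

It remains to see that $u=v$. Suppose that $u(f)>v(f)$ for some $0\neq f\in R$. For $j=\lceil\lambda/u(f)\rceil$, the ideal $\fa_\lambda(u)$ contains $\fa_\lambda(v)+f^jR$, and
\[
(\fa_\lambda(v)+f^jR)/\fa_\lambda(v)\cong R/\fa_{\lambda-jv(f)}(v).
\]
Letting $\lambda\to\infty$ gives $\vol(v)-\vol(u)\ge(1-v(f)/u(f))^nV>0$, a contradiction.
\end{proof}

\begin{lemma}\label{l:exist}
If $X$ and $x$ are defined over an algebraically closed field $k\subset\C$, then there is a witness defined over $k$.
\end{lemma}

\begin{proof}
We first work over $\C$. Let $v$ be the minimizer with $A(v)=1$. Choose the $f_i$ as in Theorem \ref{t:SD}(3) and put $a_i=v(f_i)$.

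The grading of $W$ is the unique minimum point of $\vol$ on the slice $\langle\chi_0,\cdot\rangle=1$ of its Reeb cone. The function and the slice are defined over $\Q$, so this point is algebraic, as observed in \cite{MSY,DS2}. Thus the $a_i$ are algebraic.

The valuation $v$ is a competitor in \eqref{e:LP}. Any competitor $u$ has $\vol(u)\le\vol(v)$, so $A(u)\ge1$ by the minimality of $v$. This gives (1).

Theorems \ref{t:SD}(3) and \ref{t:K}(3) give (2) and (3), with $C$ K-polystable. Enlarge the torus of $C$ to a maximal one. We have $A_W(\wt_\xi)=1$, since $\hvol(o,W)=\hvol(x,X)=\vol(v)$. So $A_C(\wt_\xi)=1$ as well. Since $\wt_\xi$ is the minimizer on $C$, the vector $\xi$ is balanced. This gives (4), and Theorem \ref{t:test}(2) gives (5).

Now run the checking program on this witness. The finitely generated $k$-algebra $P$ of Section \ref{ss:alg} has a homomorphism to $k$. Specializing the run along it leaves $X$ and $x$ unchanged and produces a witness over $k$.
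\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:family}]
Let $k$ be the algebraic closure of the field generated by the coefficients of the input. Enumerate all candidate witnesses over $k$, and check them one after another. By Lemma \ref{l:exist} the search ends, and by Lemma \ref{l:sound} the witness found contains the required output. This proves Theorem \ref{t:main}.

The search is a program in the sense of Section \ref{ss:alg}, and it ends on every complex klt input. So Theorem \ref{t:family} follows from Lemma \ref{l:family}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:SE}]
By Collins--Sz\'ekelyhidi \cite{CS}, a multiple of $\xi$ is the Reeb vector of a Ricci-flat K\"ahler cone metric on $Y$ if and only if $(Y,\xi)$ is K-polystable. Compute $\hvol(o,Y)$ and $C$ by Theorem \ref{t:main}. By Tarski's theorem, decide whether some $\xi\in N^+$ with $\langle\chi_0,\xi\rangle=1$ has $\vol(\xi)=\hvol(o,Y)$. If none does, there is no metric.

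Otherwise $\xi$ is unique and computable, and $(Y,\xi)$ is K-semistable. It is K-polystable exactly when $Y$ and $C$ have isomorphic $\xi$-graded coordinate rings. A graded homomorphism is determined by the images of finitely many generators, which lie in finite-dimensional spaces. So the existence of mutually inverse graded homomorphisms is the solvability of a finite polynomial system, and this is decidable.
\end{proof}

The procedure just given decides K-semistability and K-polystability whether or not the singularity is isolated. We use this in the last proof.

\begin{proof}[Proof of Corollary \ref{c:limits}]
By \cite{KMM,Kol}, we can compute a bound for $(-K)^n$ on Fano $n$-folds and an integer $r_0$ such that $-r_0K$ is very ample on all of them. For each multiple $r$ of $r_0$, their embeddings by $|-rK|$ therefore lie in a computable finite union of Hilbert schemes.

In this union, let $Z_r$ be the locus of K-semistable klt Fano varieties embedded by $|-rK|$. It is locally closed. Sending a variety to its K-polystable degeneration defines a morphism from $Z_r$ to the K-moduli space, which is separated \cite{Xu2}. Let $U_r\subset Z_r$ be the set of smooth K-polystable members. These are the K\"ahler--Einstein manifolds \cite{Ber,CDS}. The set $Z'_r=Z_r\cap\overline{U_r}$ is locally closed and dense in $\overline{U_r}$, hence open in it.

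Passing from a Fano variety to its anticanonical cone preserves both stability notions and the K-polystable degeneration \cite{LWX}. So, by Lemma \ref{l:family}, the sets $U_r$ and $Z'_r$ are constructible and computable.

Call $r$ \emph{sufficient} if there is $\rho>0$ such that every $\mathrm{PGL}$-orbit in $U_r$ has a point at distance at least $\rho$ from $\overline{U_r}\setminus Z_r'$, in a fixed semialgebraic metric. Equivalently, a compact subset of $Z_r'$ meets all these orbits. This condition is decidable by Tarski's theorem.

By \cite{DS1}, for $r$ large and divisible, the Hilbert points given by $L^2$-orthonormal bases have a compact closure whose members are exactly the Gromov--Hausdorff limits. These limits are K-polystable by \cite{Ber}. So a sufficient $r$ exists, and we find one by trying the multiples of $r_0$ in turn.

For sufficient $r$, the Gromov--Hausdorff limits are exactly the K-polystable degenerations of the members of $Z_r'$. Indeed, any sequence of K\"ahler--Einstein Fano $n$-folds has a subsequence that converges both in the Gromov--Hausdorff sense and, after projective transformations, in $Z'_r$. The two limits define the same point of the K-moduli space, by \cite{DS1} and separatedness. Every member of $Z'_r$ arises from such a sequence, since $U_r$ is dense.

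For a member of $Z_r'$, Theorem \ref{t:main} computes its K-polystable degeneration $Y$. Theorem \ref{t:family}, applied to the points of $Y$, computes the set of local volumes of $Y$. A search finds the least very ample multiple of $-K_Y$. Apply Lemma \ref{l:family} to these discrete invariants over $Z_r'$. Then divide the volumes by $n^n$ and take a common multiple of the integers.
\end{proof}

\section{Discussion}

\subsection{Running time}
We have given no bound on the running time, and the algorithm is not practical as it stands. The size of a witness depends on the degrees in which the rings of $W$ and $C$ are generated, and on the gap below $V$ used in Proposition \ref{p:uniform}. Once $C$ and this gap are known, \eqref{e:num} bounds $q$ explicitly.

\begin{question}
Can $\hvol(x,X)$ be computed in time bounded by a fixed tower of exponentials in the size of the input? For isolated hypersurface singularities of fixed dimension, is there a certificate with $q$ polynomial in the Milnor number?
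\end{question}

\subsection{The metric on the cone}
Theorem \ref{t:main} computes the tangent cone as an affine variety with a Reeb vector. This determines the Ricci-flat cone metric up to isometry \cite{DS2}, and it gives the growth rates of holomorphic functions exactly. It does not give the other metric invariants.

\begin{question}
Can the diameter and the Laplace eigenvalues of the link of a K-polystable Fano cone be computed to any prescribed accuracy, even when the link is singular?
\end{question}

\end{document}
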